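\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\W}{\mathcal W}
\newcommand{\Wt}{\widetilde{\mathcal W}}
\newcommand{\F}{\mathcal F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Derived equivalences and the Weyl group]{Reflection functors, derived equivalences, and an unsolvable problem in the Weyl group of a quiver}
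\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate derived equivalences of finite-dimensional algebras to the action of the Weyl group of a bipartite quiver on flags of linear forms on the root lattice. Over a field of characteristic zero, each flag determines a symmetric algebra. Two flags of the same type give derived equivalent algebras if and only if they are conjugate under the Weyl group extended by the automorphisms of the graph. For a suitable quiver, no algorithm decides whether two flags are conjugate. Hence derived equivalence of finite-dimensional algebras is undecidable in characteristic zero, even if one of the two algebras is fixed. As a second application, we show that the isomorphism problem is unsolvable for affine varieties in characteristic zero and for finitely generated commutative rings.
\end{abstract}
\maketitle

\section*{Introduction}

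The reflection functors of Bernstein, Gelfand, and Ponomarev \cite{bgp} compare the representations of two quivers that differ by reversing the arrows at a sink, and they act on dimension vectors as simple reflections. A composition of such functors thus gives a word in the Weyl group $\W$ of the underlying graph. Kleiner and Pelley \cite{kp} showed that information travels in both directions here. An indecomposable preprojective module is determined by an element of $\W$, and the existence of infinitely many such modules forces the powers of a Coxeter element to be reduced. Speyer \cite{sp} extended the last statement to all infinite irreducible Coxeter groups.

Reflection functors are the first examples of derived equivalences. By Happel \cite{hap}, the path algebras of two quivers without oriented cycles are derived equivalent exactly when the quivers are related by reflections, which is a finite check. Rickard \cite{r1} proved that two arbitrary algebras are derived equivalent exactly when one is the endomorphism algebra of a tilting complex over the other, but his theorem does not tell whether such a complex exists. Complete invariants have since been found for several classes, among them the representation-finite selfinjective algebras \cite{as}, the gentle algebras \cite{aps}, and the Brauer graph algebras \cite{oz}. Behind these classifications stands the question whether derived equivalence can be recognized in general.

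We answer this question in the negative. There is a finite-dimensional symmetric $\QQ$-algebra $A$ such that no algorithm decides, from the structure constants of an algebra $B$, whether $B$ is derived equivalent to $A$. This remains so if $B$ is known to be symmetric, with the same dimension and Cartan matrix as $A$, and if scalars are extended to any field of characteristic zero (Theorem \ref{main}). Consequently, no effective list of computable derived invariants is complete (Corollary \ref{invariants}).

The obstruction comes from the Weyl group. For a bipartite graph $\Gamma$, we attach a symmetric algebra $A(\F)$ to each flag $\F$ of linear forms on the root lattice, and we classify these algebras. For flags of a given type, the derived equivalence classes correspond to the orbits of $\W\rtimes\Aut\Gamma$ (Theorem \ref{classification}). On the other hand, for a suitable $\Gamma$ it is undecidable whether two flags lie in the same orbit (Theorem \ref{orbit}). By contrast, the conjugacy problem in $\W$ is solvable (Krammer \cite{kr}), and so is the orbit problem for linear actions of arithmetic groups (Grunewald and Segal \cite{gs}).

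Theorem \ref{orbit} also has an application outside representation theory. Adding one monomial to the Tits form of $\Gamma$ turns the simple reflections into nonlinear automorphisms of affine space. We use them to prove that no algorithm decides whether two affine varieties given by equations over $\QQ$ are isomorphic, either over $\QQ$ or over any larger field, or whether two finitely generated commutative rings are isomorphic (Theorem \ref{varieties}). Both problems are listed as open in Poonen's survey \cite{po}. The closest earlier result we know is that of Kanel-Belov and Chilikov \cite{kbc}, who proved that the existence of an embedding of one affine variety into another is undecidable.

Several of our tools have well-known sources. Weyl groups act by Morita equivalences on the parameters of deformed preprojective algebras (Crawley-Boevey and Holland \cite{cbh}; see also Hodges \cite{ho}), and Lesieutre \cite{le} used a Weyl group orbit to find infinitely many derived equivalent threefolds. The group in Section \ref{S:flags} is a variant of Mihailova's \cite{mi}, and it enters $\W$ by folding (compare \cite{mu}). Section \ref{S:roots} combines the higher homotopies of Shamash and Eisenbud \cite[\S7]{ei} with the trace argument of \cite{cbh}. The descent in Section \ref{S:var} is that of Markoff and Hurwitz, which was applied to polynomial automorphisms in \cite{hor,htz}. For algorithmic questions on quiver mutation, another descendant of reflections, see \cite{so,ahjl}.

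The paper is arranged as follows. Section \ref{S:prelim} fixes notation and states the results we take from the literature. Section \ref{S:flags} is combinatorial and translates the word problem of a group into the orbit problem for flags. In Section \ref{S:roots} we show that the classes of certain complexes over the zigzag algebra of $\Gamma$ are real roots. This is what confines an arbitrary derived equivalence to the Weyl group, rather than to the much larger isometry group of the root lattice. The main results are proved in Section \ref{S:main}. Section \ref{S:var}, which does not depend on Sections \ref{S:roots} and \ref{S:main}, treats varieties and rings.

Our arguments need characteristic zero. They leave open the corresponding questions over finite fields, for algebras of finite global dimension, and for smooth projective varieties.

\section{Preliminaries}\label{S:prelim}

Let $k$ be a field of characteristic zero. Let $\Gamma$ be a finite connected graph without loops, with vertex set $\Gamma_0=\{1,\dots,n\}$, $n>1$, and with $m_{xy}$ edges between $x$ and $y$. We assume that $\Gamma$ is bipartite, and we fix signs $\eps_x=\pm1$ such that $\eps_x=-\eps_y$ whenever $m_{xy}>0$.

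The {\it root lattice} $Q$ has a basis $\alpha_1,\dots,\alpha_n$ and the symmetric bilinear form $(\alpha_x,\alpha_y)=2\delta_{xy}-m_{xy}$. The {\it height} $\hgt v$ of $v\in Q$ is the sum of its coordinates. We write $v>0$ if $v\neq0$ has no negative coordinate, and $v<0$ if $-v>0$. The {\it Weyl group} $\W$ is generated by the reflections $\sigma_x(v)=v-(\alpha_x,v)\alpha_x$, and the vectors $w\alpha_x$, $w\in\W$, are the {\it real roots}. Each real root is positive or negative. The group $\W$ is a Coxeter group in which $\sigma_x\sigma_y$ has infinite order if $m_{xy}\ge2$, and its length function satisfies $\ell(w\sigma_x)<\ell(w)$ if and only if $w\alpha_x<0$ \cite[Lemma 3.11 and Proposition 3.13]{kac}.

The group $\Aut\Gamma$ of permutations of $\Gamma_0$ preserving the numbers $m_{xy}$ acts on $Q$ and normalizes $\W$. We put $\Wt=\W\rtimes\Aut\Gamma$. The next statement is a special case of \cite[Theorem 4.1]{hrt}; compare \cite[Proposition 5.9]{kac}.

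\begin{thm}\label{rootbasis}
If an isometry $\phi$ of $Q$ maps the set of real roots onto itself, then $\phi\in\Wt$ or $-\phi\in\Wt$.
\end{thm}

\begin{defn}
Put $Q^*=\Hom(Q,k)$. A {\it flag} $\F$ is a chain $F_1\supseteq\dots\supseteq F_s$, $s\ge1$, of nonzero subspaces of $Q^*$. Its {\it type} is $(\dim F_1,\dots,\dim F_s)$. For an automorphism $\phi$ of $Q$, the flag $\F\phi$ consists of the spaces $F_j\phi=\{\lambda\circ\phi\mid\lambda\in F_j\}$. Flags $\F$ and $\F'$ are {\it conjugate} if $\F'=\F w$ for some $w\in\Wt$.
\end{defn}

Flags over $\QQ$ are conjugate if and only if their extensions to $k$ are conjugate.

For a finite-dimensional $k$-algebra $B$, let $\per B$ be the homotopy category of bounded complexes of finitely generated projective right $B$-modules. Its Grothendieck group $K_0(B)$ carries the Euler form $\sum_i(-1)^i\dim\Hom(T,T'[i])$. We call $T\in\per B$ {\it self-orthogonal} if $\Hom(T,T[i])=0$ for all $i\ne0$, and {\it tilting} if, in addition, $T$ generates $\per B$ as a thick subcategory. All equivalences are $k$-linear and triangulated. Algebras are {\it derived equivalent} if their bounded derived categories are equivalent. The following facts are due to Rickard \cite{r1,r2}.

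\begin{thm}\label{rickard}
Let $B$ and $B'$ be finite-dimensional $k$-algebras.
\begin{itemize}
\item[(a)] $B$ and $B'$ are derived equivalent if and only if $\per B$ and $\per B'$ are equivalent, if and only if $B'\cong\End T$ for a tilting complex $T\in\per B$.
\item[(b)] If $T\in\per B$ is tilting, then the action of the center of $B$ on $T$ defines an isomorphism from that center onto the center of $\End T$.
\end{itemize}
\end{thm}

The algebra $B$ is {\it symmetric} if it has a {\it symmetrizing form}, that is, a linear form $\tau$ with $\tau(ab)=\tau(ba)$ whose kernel contains no nonzero ideal. For symmetric algebras, the part of the reflection functors is played by the twists of Rouquier--Zimmermann and Seidel--Thomas \cite{rz,st}; see \cite{gr} for the statement in this generality.

\begin{thm}\label{twist}
Let $B$ be symmetric, and let $e\in B$ be an idempotent such that $eBe\cong k[z]/(z^2)$. Then tensoring with the cone of the multiplication map $Be\otimes_keB\to B$ is an autoequivalence of $\per B$.
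\end{thm}

Let $\tau$ be a symmetrizing form on $B$, and let $f$ be an endomorphism of $T\in\per B$. Write each term of $T$ as a direct sum of modules $eB$, so that each component $f^i$ is a matrix over $B$, and put
$$\tau_T(f)=\sum_i(-1)^i\tau(\tr f^i).$$
This number depends only on the homotopy class of $f$. Moreover, $\tau_T(gf)=\tau_{T'}(fg)$ for $f:T\to T'$ and $g:T'\to T$.

\section{Orbits of flags}\label{S:flags}

In this section $k=\QQ$, and we construct one particular graph $\Gamma$.

By the theorem of Novikov and Boone, there is a finitely presented group $G_0$ with unsolvable word problem (see \cite[Chapter IV]{ls}). For each of its generators $a$ in turn, adjoin an element $u$ with $u^2=(ua)^2=1$. This amounts to amalgamating with the dihedral group $\langle a\rangle\rtimes\ZZ/2$ over $\langle a\rangle$, so $G_0$ embeds in the resulting group $G_1$. Hence $G_1$ has unsolvable word problem. It is generated by the involutions $u$ and $ua$, so it has a finite presentation
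$$G_1=\langle u_1,\dots,u_{m-1}\mid u_j^2=1,\ r=1\ (r\in\mathcal R)\rangle,\qquad m\ge3.$$
Let $U=\langle u_1,\dots,u_m\mid u_j^2=1\rangle$, and let $N$ be the normal closure of $\mathcal R$ in $U$. Then $U/N$ is the free product $G_1*\langle u_m\rangle$.

\begin{defn}
Let $h_1,\dots,h_l$ be a list of the elements $(u_j,ru_jr^{-1})$ of $U\times U$, where $1\le j\le m$ and $r\in\mathcal R\cup\{1\}$. Let $H$ be the subgroup they generate.
\end{defn}

\begin{prop}\label{mihailova}
\begin{itemize}
\item[(a)] If $(h',h'')\in H$, then $h'N=h''N$.
\item[(b)] If $a\in N$, then $(1,au_ma^{-1}u_m)\in H$.
\end{itemize}
\end{prop}

\begin{proof}
(a) This holds for the generators of $H$.

(b) Since $H$ contains the diagonal, $K=\{u\mid(1,u)\in H\}$ is a normal subgroup of $U$. It contains $u_jru_jr^{-1}$ for all $j$ and all $r\in\mathcal R$. Hence the image of $\mathcal R$ in $U/K$ is central, and so is the image of $N$.
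\end{proof}

The group $U$ is the Weyl group of the generalized Cartan matrix of size $m$ whose off-diagonal entries all equal $-2$. Thus it acts faithfully on the corresponding root lattice $L$. The form on $L$ takes only even values, and it is nondegenerate because its matrix has eigenvalues $4$ and $4-2m$. Let $U\times U$ act on the orthogonal sum $\Lambda=L\oplus L$. Each $h_i$ is the product of the reflections in two vectors $v_{i,1}\in L\oplus0$ and $v_{i,2}\in0\oplus L$ with $(v_{i,p},v_{i,p})=2$. Therefore
\begin{equation}\label{hi}
h_i(v)=v-(v_{i,1},v)v_{i,1}-(v_{i,2},v)v_{i,2}.
\end{equation}
The vectors $v_{i,p}$ generate $\Lambda$, as those with $r=1$ already do.

\begin{defn}\label{graph}
The vertices of $\Gamma$ are the quadruples $x=(i,p,\eta,\eps)$ with $1\le i\le l$, $p\in\{1,2\}$, and $\eta,\eps\in\{\pm1\}$. Put $\eps_x=\eps$ and $v_x=\eta v_{i,p}$. The eight vertices with first entry $i$ form the {\it block} $E_i$. Fix an integer $\mu$ greater than all $|(v_x,v_y)|$. Set
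$$m_{xy}=\mu-\tfrac12(v_x,v_y)$$
if $x$ and $y$ lie in different blocks and $\eps_x\ne\eps_y$, and set $m_{xy}=0$ otherwise.
\end{defn}

The graph $\Gamma$ is bipartite, and it is connected because $l\ge3$. Let $\pi:Q\to\Lambda$ be the surjection given by $\pi(\alpha_x)=v_x$, and put
$$\rho_i=\prod_{x\in E_i}\sigma_x,\qquad\theta_i=\sum_{x\in E_i}\alpha_x,\qquad\Theta=\sum_i\QQ\theta_i.$$
The factors of $\rho_i$ commute, since no edge joins two vertices of a block. Note that $\pi(\theta_i)=0$.

\begin{prop}\label{folding}
\begin{itemize}
\item[(a)] $\pi\rho_i=h_i\pi$ and $\rho_i\Theta=\Theta$ for all $i$.
\item[(b)] If $w\in\Wt$ and $w\Theta=\Theta$, then $w=\kappa\rho$, where $\kappa\in\Aut\Gamma$ and $\rho$ is a product of elements $\rho_i$.
\end{itemize}
\end{prop}

\begin{proof}
(a) If $y\in E_i$, then $\pi\rho_i\alpha_y=-v_y=h_iv_y$. If $y\notin E_i$, then $\rho_i\alpha_y=\alpha_y+\sum_{x\in E_i}m_{xy}\alpha_x$, and \eqref{hi} gives
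$$\pi\rho_i\alpha_y=v_y+\sum_{p,\eta}\Bigl(\mu-\tfrac12\eta(v_{i,p},v_y)\Bigr)\eta v_{i,p}=h_iv_y.$$
Summing over $p$ and $\eta$ in the same way, we get
\begin{equation}\label{theta}
(\theta_j,\alpha_y)=2\ \text{ for }y\in E_j,\qquad(\theta_j,\alpha_y)=-4\mu\ \text{ for }y\notin E_j.
\end{equation}
Hence $\rho_i\theta_j-\theta_j$ is a multiple of $\theta_i$.

(b) The $l\times l$ matrix with diagonal entries $2$ and off-diagonal entries $-4\mu$ is invertible. By \eqref{theta}, the forms $(\theta,-)$ with $\theta\in\Theta$ are therefore exactly the linear forms whose value at $\alpha_y$ depends only on the block of $y$. The height is such a form. Since $w$ is an isometry preserving $\Theta$, so is $\hgt\circ\,w$.

Write $w=\kappa w_0$ with $\kappa\in\Aut\Gamma$ and $w_0\in\W$, and use induction on $\ell(w_0)$. If $w_0\ne1$, then $w_0\alpha_x<0$ for some $x$, say $x\in E_i$. Since $\hgt\circ\,w_0=\hgt\circ\,w$, we have $w_0\alpha_y<0$ for every $y\in E_i$. These eight simple roots are pairwise orthogonal, so $\ell(w_0\rho_i)=\ell(w_0)-8$. By (a), the induction hypothesis applies to $w\rho_i$.
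\end{proof}

\begin{thm}\label{orbit}
For the graph of Definition \ref{graph}, there is a computable sequence $\F_0,\F_1,\F_2,\dots$ of flags over $\QQ$, all of the same type, such that the set
$$\mathcal N=\{i>0\mid\F_i\text{ is conjugate to }\F_0\}$$
is recursively enumerable but not recursive.
\end{thm}

\begin{proof}
Choose an orthogonal basis $b_1,\dots,b_{2m}$ of $\Lambda\otimes\QQ$, so that $(b_j,b_j)\ne0$ for all $j$. For $g\in U\times U$, define a flag $\F(g)$ as follows. Its first term consists of the forms vanishing on $\Theta$. For $1\le j\le2m$, its term of index $j+1$ is spanned by the forms $v\mapsto(b_i,g\pi v)$ with $i\ge j$. The type of $\F(g)$ does not depend on $g$, and Proposition \ref{folding}(a) gives
\begin{equation}\label{equivariant}
\F(g)\rho_i=\F(gh_i).
\end{equation}

The flag $\F(g)$ determines the span of $g^{-1}b_j,\dots,g^{-1}b_{2m}$ for each $j$. By orthogonality it determines the lines $\QQ g^{-1}b_j$, and hence the vectors $g^{-1}b_j$ up to sign. Thus the map $g\mapsto\F(g)$ has finite fibers, and the set
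$$\Sigma=\{g\in U\times U\mid\F(g)=\F(1)\kappa\text{ for some }\kappa\in\Aut\Gamma\}$$
is finite. Fix $e>0$ such that, for all $(g',g'')\in\Sigma$, the image of $g''(g')^{-1}$ in the free product $G_1*\langle u_m\rangle$ has fewer than $4e$ syllables.

Let $a$ be a word in $u_1,\dots,u_{m-1}$. Put $\hat a=(au_ma^{-1}u_m)^e$ and $g_a=(1,\hat a)$. We claim that $\F(g_a)$ is conjugate to $\F(1)$ if and only if $a=1$ in $G_1$.

If $a=1$ in $G_1$, then $g_a\in H$ by Proposition \ref{mihailova}(b), and the flags are conjugate by \eqref{equivariant}. Conversely, let $\F(g_a)=\F(1)w$ with $w\in\Wt$. Comparing first terms gives $w\Theta=\Theta$, so $w=\kappa\rho$ as in Proposition \ref{folding}(b). By \eqref{equivariant},
$$\F(1)\kappa=\F(g_a)\rho^{-1}=\F(g_ah)$$
for some $h=(h',h'')\in H$. Hence $(h',\hat ah'')\in\Sigma$. By Proposition \ref{mihailova}(a) and the choice of $e$, the image of $\hat a$ in $G_1*\langle u_m\rangle$ has fewer than $4e$ syllables. It would have exactly $4e$ syllables if $a\ne1$ in $G_1$. The claim follows.

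It remains to list all words as $a_1,a_2,\dots$ and to put $\F_0=\F(1)$ and $\F_i=\F(g_{a_i})$.
\end{proof}

\section{Self-orthogonal complexes and real roots}\label{S:roots}

We return to an arbitrary pair $k,\Gamma$ as in Section \ref{S:prelim}. Replace each edge of $\Gamma$ by a pair of opposite arrows $a,a^*$, with $a^{**}=a$, and compose paths from right to left. The following algebra was studied in \cite{hk}.

\begin{defn}
The {\it zigzag algebra} $Z$ has a basis consisting of the vertex idempotents $e_x$, the arrows, and elements $z_x\in e_xZe_x$, $x\in\Gamma_0$. For an arrow $a$ starting at $x$ we have $a^*a=z_x$. All other products of two arrows, and all products of three arrows, are zero.
\end{defn}

Thus $Z$ is the trivial extension of the path algebra of $\Gamma$, oriented so that each vertex is a sink or a source. It has a symmetrizing form $\tau$ that equals $1$ on each $z_x$ and $0$ on the other basis elements. Its center is $C=k\oplus J$, where $J$ is spanned by the $z_x$ and $J^2=0$.

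We identify $K_0(Z)$ with $Q$ by $[e_xZ]=\eps_x\alpha_x$. Since $\dim e_yZe_x=2\delta_{xy}+m_{xy}$, the Euler form becomes the form $(-,-)$. Define an isomorphism $z:Q^*\to J$ by
$$z(\lambda)=\sum_x\eps_x\lambda(\alpha_x)z_x.$$
Then for every $T\in\per Z$,
\begin{equation}\label{trace}
\tau_T(z(\lambda))=\lambda([T]).
\end{equation}

\begin{rmk}\label{lift}
The autoequivalence of $\per Z$ that Theorem \ref{twist} attaches to $e_x$ acts on $Q$ as $\sigma_x$. An element $\kappa\in\Aut\Gamma$ lifts to an automorphism of $Z$. Since $\Gamma$ is connected, $\kappa$ preserves all the signs $\eps_x$ or reverses them all, so this automorphism acts on $Q$ as $\pm\kappa$.
\end{rmk}

\begin{prop}\label{roots}
If $T\in\per Z$ is self-orthogonal and its class $\beta=[T]$ satisfies $(\beta,\beta)=2$, then $\beta$ is a real root.
\end{prop}

\begin{proof}
We first show that $\beta>0$ or $\beta<0$. Let $b$ be the total number of indecomposable summands of the terms of $T$. Choose $\lambda\in Q^*$ that vanishes on $\beta$ but on none of the finitely many vectors $v\in Q$ with $v>0$, $\hgt v\le b$, and $v\notin\QQ\beta$.

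We have $\dim\End T=(\beta,\beta)=2$. The image of $J$ in $\End T$ consists of nilpotent elements, so its dimension is at most $1$. By \eqref{trace}, $\tau_T$ is nonzero on this image, and hence injective on it. Therefore $z(\lambda)$ is null-homotopic on $T$. If $d_0$ is the differential of $T$, this means that $d_0d_1+d_1d_0=z(\lambda)$ for a $Z$-linear map $d_1$ of degree $-1$.

We construct maps $d_j$ of degree $1-2j$ such that
$$\sum_{i=0}^jd_id_{j-i}=0\qquad(j\ge2).$$
Suppose that $d_0,\dots,d_{j-1}$ have been found, and put $o=\sum_{0<i<j}d_id_{j-i}$. Expand $d_0o-od_0$ by the relations already known. The products of three maps of positive index cancel in pairs, leaving $z(\lambda)d_{j-1}-d_{j-1}z(\lambda)=0$. So $o$ is a chain map $T\to T[2-2j]$. It is null-homotopic because $T$ is self-orthogonal, and this gives $d_j$. Since $T$ is bounded, $\sum_jd_j$ is a finite sum, and its square is $z(\lambda)$.

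Consider pairs $(M,\partial)$, where $M=M^+\oplus M^-$ is a finitely generated projective $Z$-module with $[M^+]-[M^-]=\beta$, and $\partial$ is an endomorphism with $\partial M^\pm\subseteq M^\mp$ and $\partial^2=z(\lambda)$. The even and odd parts of $T$ give such a pair. Choose a pair in which $M$ has the fewest indecomposable summands. We claim that $\partial M\subseteq\rad M$. Otherwise $\partial$ restricts to a split monomorphism on some indecomposable summand $P$ of $M^+$ or $M^-$. Then $P\oplus\partial P$ is a direct summand of $M$, and it is stable under $\partial$ because $z(\lambda)P\subseteq P$. The quotient by it is a smaller pair, a contradiction.

Write $M^\pm=\bigoplus_xV_x^\pm\otimes e_xZ$ and $V_x=V_x^+\oplus V_x^-$. By the claim,
$$\partial=\sum_aX_a\otimes a+\sum_xY_x\otimes z_x,$$
where an arrow $a:x\to y$ acts by left multiplication and $X_a:V_x\to V_y$ reverses the superscripts. Comparing the coefficients of $z_x$ in $\partial^2=z(\lambda)$, we get
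\begin{equation}\label{preproj}
\sum_{a\text{ starting at }x}\eps_xX_{a^*}X_a=\lambda(\alpha_x)\,\mathrm{id}_{V_x}.
\end{equation}
Put $V'_x=V_x^{\eps_x}$ and $V''_x=V_x^{-\eps_x}$. Adjacent vertices have opposite signs, so the maps $X_a$ preserve each of the families $V'$ and $V''$. Their dimension vectors $v',v''\in Q$ have height at most $b$, and $v'-v''=\beta$.

Take the trace of \eqref{preproj} on $V'_x$ and sum over $x$. The terms belonging to $a$ and $a^*$ cancel, so $\lambda(v')=0$. Likewise $\lambda(v'')=0$. By the choice of $\lambda$, both $v'$ and $v''$ lie in $\QQ\beta$. At least one of them is nonzero, so $\beta>0$ or $\beta<0$.

By Remark \ref{lift}, every vector $\pm w\beta$ with $w\in\W$ is the class of a self-orthogonal complex, and is therefore positive or negative. Among these vectors choose a positive one, $\beta_0$, of least height. Since $(\beta_0,\beta_0)>0$, we have $(\beta_0,\alpha_x)>0$ for some $x$. Then $\sigma_x\beta_0$ has smaller height than $\beta_0$, so it is negative. As $\sigma_x$ changes only one coordinate, $\beta_0$ is a multiple of $\alpha_x$. Now $(\beta_0,\beta_0)=2$ gives $\beta_0=\alpha_x$.
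\end{proof}

\section{Derived equivalences and the Weyl group}\label{S:main}

We now enlarge the center of $Z$ so that it records a flag.

\begin{defn}\label{algebra}
Let $\F=(F_1,\dots,F_s)$ be a flag, and let $X$ be the external direct sum of the $F_j$. Let $D=D_0\oplus D_1\oplus D_2$ be the commutative graded algebra with
$$D_0=k,\qquad D_1=X\oplus X^*,\qquad D_2=k\omega_0,$$
in which $XX=X^*X^*=0$ and $\lambda\xi=\xi(\lambda)\omega_0$ for $\lambda\in X$, $\xi\in X^*$. Let $c_j\in J\otimes F_j^*\subseteq J\otimes D_1$ be the element corresponding to the linear map $z:F_j\to J$. Put
$$A(\F)=(Z\otimes D)[\zeta_1,\dots,\zeta_s]\big/\bigl(\zeta_j^{\,j+2}-c_j\mid1\le j\le s\bigr),$$
where the $\zeta_j$ are central variables, and put $\omega=\omega_0\prod_j\zeta_j^{\,j+1}$.
\end{defn}

The definition involves no choice of bases, and it commutes with extension of scalars.

\begin{prop}\label{structure}
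Let $A=A(\F)$, let $R$ be its center, and let $\mathfrak m=\rad R$.
\begin{itemize}
\item[(a)] $R$ is a free $C$-module, and $A=Z\otimes_CR$.
\item[(b)] The ideal $I$ generated by $D_1$ and the $\zeta_j$ is nilpotent, and $A/I=Z$. There is a finite filtration of $A$ by ideals whose factors are all isomorphic to $A/I$ as $A$-bimodules.
\item[(c)] $A$ has a symmetrizing form $\tau$ with $\tau(z_x\omega)=1$ for all $x$. The socle of $R$ is $J\omega$.
\item[(d)] Put $\nu=2+\sum_{i=1}^s(i+1)$. Then $J\omega\cap\mathfrak m^{\nu+j+1}=z(F_j)\omega$ for $1\le j\le s$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The monomials $\zeta^f=\prod\zeta_j^{f_j}$ with $0\le f_j\le j+1$ form a basis of $A$ over $Z\otimes D$. Multiplying them by a homogeneous basis of $D$ that contains $\omega_0$, we get a basis of $A$ over $Z$ that consists of central elements and contains $\omega$. An element is central exactly when its coordinates in this basis lie in $C$.

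(b) The generators of $I$ are central and nilpotent, and $c_j\in I$. This gives the first assertion. Since $A$ is free over $D$, a composition series of $D$ yields a filtration of $A$ with factors isomorphic to
$$A/D_1A=Z[\zeta_1,\dots,\zeta_s]/(\zeta_j^{\,j+2}).$$
Refine each factor by a composition series of $k[\zeta_1,\dots,\zeta_s]/(\zeta_j^{\,j+2})$.

(c) The annihilator of $D_1$ in $A$ is $\omega_0A\cong A/D_1A$, so the annihilator of $I$ is $Z\omega$. Define $\tau$ by applying the symmetrizing form of $Z$ to the coordinate at $\omega$. Then $\tau(ab)=\tau(ba)$ by (a). A nonzero ideal of $A$ meets the annihilator of the nilpotent ideal $I$. It therefore contains $\mathfrak a\omega$ for a nonzero ideal $\mathfrak a$ of $Z$, and $\tau(\mathfrak a\omega)\ne0$. Finally, $\mathfrak m$ is generated by $J$, $D_1$, and the $\zeta_j$. So the socle of $R$ is the annihilator of $J$ in $C\omega$, which is $J\omega$.

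(d) The space $R$ is the direct sum of the spaces $D_i\zeta^f$ and $JD_i\zeta^f$, with $f$ as in (a), and $J\omega$ is one of these summands. Each product of elements of $J\cup D_1\cup\{\zeta_1,\dots,\zeta_s\}$ lies in a single summand. Hence $J\omega\cap\mathfrak m^p$ is spanned by the products of at least $p$ such elements that lie in $J\omega$.

Since $J^2=0$ and $c_i\in J\otimes D_1$, the nonzero products in $J\omega$ are of two kinds. Those of the first kind consist of an element of $J$, two elements of $D_1$, and $\prod_j\zeta_j^{\,j+1}$. They have $\nu+1$ factors. Those of the second kind consist of one element of $D_1$ and $\zeta_i^{\,i+2}\prod_j\zeta_j^{\,j+1}$ for some $i$. They have $\nu+i+1$ factors, and for a given $i$ they span $z(F_i)\omega$, because $D_1c_i=z(F_i)\omega_0$. As the $F_i$ decrease, (d) follows.
\end{proof}

By Proposition \ref{structure}(b), the functor $T\mapsto\overline T=T\otimes_AZ$ identifies $K_0(A)$ with $K_0(Z)=Q$. The Cartan matrix and the Euler form of $A$ are those of $Z$ multiplied by $\dim A/\dim Z$, a number that depends only on the type of $\F$.

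\begin{prop}\label{weyl}
Let $\F$ and $\F'$ be flags of the same type, and let $\phi$ be the automorphism of $Q$ induced by an equivalence $\Phi:\per A(\F')\to\per A(\F)$. Then $\phi\in\Wt$ or $-\phi\in\Wt$.
\end{prop}

\begin{proof}
The equivalence preserves the Euler forms, so $\phi$ is an isometry. Put $A=A(\F)$. For a vertex $x$, the complex $T=\Phi(e_xA(\F'))$ is self-orthogonal. The filtration of Proposition \ref{structure}(b) induces a finite filtration of the complex $\Hom_A^\bullet(T,T)$ whose factors are all isomorphic to
$$K=\Hom^\bullet_A(T,\overline T)=\Hom^\bullet_Z(\overline T,\overline T).$$
Let $p$ and $q$ be the least and the greatest degree in which $K$ has nonzero cohomology. By the long exact sequences, $H^p(K)$ embeds in $\Hom(T,T[p])$ through the first step of the filtration, and $H^q(K)$ is a quotient of $\Hom(T,T[q])$ through the last step. Hence $p=q=0$, that is, $\overline T$ is self-orthogonal.

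By Proposition \ref{roots}, $\phi(\alpha_x)=\eps_x[\overline T]$ is a real root, so $\phi\sigma_x\phi^{-1}\in\W$. This holds for all $x$, and therefore $\phi$ maps real roots to real roots. The same argument applies to $\phi^{-1}$, and Theorem \ref{rootbasis} finishes the proof.
\end{proof}

The next statement shows that the action of an equivalence on $Q$ controls its action on the socle of the center. To include the algebra $Z$, we put $\omega=1$ for it.

\begin{prop}\label{center}
Let either $B=B'=Z$, or $B=A(\F)$ and $B'=A(\F')$, and denote the distinguished elements by $\omega\in B$ and $\omega'\in B'$. Let an equivalence $\Phi:\per B'\to\per B$ induce $\phi$ on $Q$. Let $\gamma$ be the isomorphism from the center of $B$ to the center of $B'=\End\Phi(B')$ given by Theorem \ref{rickard}(b). Then there is a nonzero $c\in k$ such that
$$\gamma(z(\lambda)\omega)=c^{-1}z(\lambda\circ\phi)\omega'\qquad\text{for all }\lambda\in Q^*.$$
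\end{prop}

\begin{proof}
Put $T=\Phi(B')$ and regard $\tau_T$ as a form on $B'$. For an arrow $a:x\to y$,
$$\tau_T(z_x\omega')=\tau_T(a^*a\omega')=\tau_T(a\omega'a^*)=\tau_T(z_y\omega').$$
Since $\Gamma$ is connected, $c=\tau_T(z_x\omega')$ does not depend on $x$.

The isomorphism $\gamma$ preserves socles, so $\gamma(z(\lambda)\omega)=z(\lambda')\omega'$ for some $\lambda'\in Q^*$. Multiply this equality by $e_x\in B'$ and apply $\tau_T$. The left side becomes the trace of $z(\lambda)\omega$ on $\Phi(e_xB')$, which equals $\eps_x\lambda(\phi\alpha_x)$ as in \eqref{trace}. The right side becomes $c\,\eps_x\lambda'(\alpha_x)$. Thus $\lambda\circ\phi=c\lambda'$, and taking $\lambda\ne0$ shows that $c\ne0$.
\end{proof}

\begin{thm}\label{classification}
For flags $\F$ and $\F'$ of the same type, the following are equivalent.
\begin{itemize}
\item[(a)] The algebras $A(\F)$ and $A(\F')$ are derived equivalent.
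\item[(b)] The flags $\F$ and $\F'$ are conjugate.
\end{itemize}
\end{thm}

\begin{proof}
(a)$\implies$(b) Choose an equivalence $\Phi:\per A(\F')\to\per A(\F)$, and let $\phi$ and $\gamma$ be as in Proposition \ref{center}. The isomorphism $\gamma$ preserves the socle and the powers of the radical. By Proposition \ref{structure}(d), it maps $z(F_j)\omega$ onto $z(F_j')\omega'$ for each $j$. Proposition \ref{center} then gives $\F'=\F\phi$. Since $-1$ fixes every flag, (b) follows from Proposition \ref{weyl}.

(b)$\implies$(a) By Remark \ref{lift}, there is an autoequivalence $\Phi$ of $\per Z$ whose action $\phi$ on $Q$ satisfies $\F'=\F\phi$. Then $T=\Phi(Z)$ is a tilting complex with $\End T=Z$. By Proposition \ref{center}, $C$ acts on $T$ through an automorphism $\gamma$ of $C$ that maps $z(F_j)$ onto $z(F'_j)$ for each $j$.

Put $A=A(\F)=Z\otimes_CR$ and $\widehat T=T\otimes_ZA$. Since $R$ is free over $C$,
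$$\Hom(\widehat T,\widehat T[i])=\Hom(T,T[i])\otimes_CR,$$
compatibly with composition. Also, $\widehat T$ generates $\per A$ because $T$ generates $\per Z$. Hence $\widehat T$ is tilting, and
$$\End\widehat T=(Z\otimes D)[\zeta_1,\dots,\zeta_s]\big/\bigl(\zeta_j^{\,j+2}-(\gamma\otimes1)c_j\bigr).$$
The isomorphisms $z^{-1}\gamma z:F_j\to F_j'$ and their contragredients identify $D$ with the corresponding algebra for $\F'$, and they carry $(\gamma\otimes1)c_j$ to the corresponding element $c_j'$. So $\End\widehat T\cong A(\F')$, and Theorem \ref{rickard}(a) applies.
\end{proof}

\begin{ex}
Let $\Gamma$ consist of two vertices joined by two edges. For $t\in k$, let $B_t$ be the algebra of the flag whose only term is spanned by the form $\alpha_1\mapsto t$, $\alpha_2\mapsto1-t$. It has two simple modules and dimension $96$. The group $\Wt$ is generated by $\sigma_1$ and the interchange of the vertices, which act by $t\mapsto-t$ and $t\mapsto1-t$. Hence $B_t$ and $B_{t'}$ are derived equivalent if and only if $t-t'$ or $t+t'$ is an integer.
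\end{ex}

We can now prove the main theorem. Algebras over $\QQ$ are given by their structure constants.

\begin{thm}\label{main}
There are a computable sequence $A_0,A_1,A_2,\dots$ of finite-dimensional symmetric $\QQ$-algebras, all with the same dimension and Cartan matrix, and a recursively enumerable nonrecursive set $\mathcal N$ with the following property. For every field $k$ of characteristic zero and every $i>0$, the $k$-algebras $A_i\otimes k$ and $A_0\otimes k$ are derived equivalent if and only if $i\in\mathcal N$.

In particular, no algorithm decides whether a given finite-dimensional $\QQ$-algebra is derived equivalent to $A_0$, either over $\QQ$ or over any fixed extension field.
\end{thm}

\begin{proof}
Take $\Gamma$, $\F_i$, and $\mathcal N$ from Theorem \ref{orbit}, and put $A_i=A(\F_i)$. Definition \ref{algebra} yields structure constants for $A_i$ from bases of the terms of $\F_i$. The algebras are symmetric by Proposition \ref{structure}(c). Their dimensions and Cartan matrices agree because the flags have the same type. Now apply Theorem \ref{classification} over $k$.
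\end{proof}

\begin{cor}\label{invariants}
Let $\iota_1,\iota_2,\dots$ be integer-valued derived invariants of finite-dimensional $\QQ$-algebras such that $\iota_j(B)$ is computable from $j$ and $B$. Then some $A_i$ satisfies $\iota_j(A_i)=\iota_j(A_0)$ for all $j$, although it is not derived equivalent to $A_0$ over any extension of $\QQ$.
\end{cor}

\begin{proof}
The set of $i>0$ with $\iota_j(A_i)\ne\iota_j(A_0)$ for some $j$ is recursively enumerable and disjoint from $\mathcal N$. If it were the complement of $\mathcal N$, then $\mathcal N$ would be recursive.
\end{proof}

\section{The Tits form and isomorphisms of affine varieties}\label{S:var}

Assume that $n\ge4$. Let $\xi_1,\dots,\xi_n$ be the basis of $Q^*$ dual to the simple roots. Put $P=k[\xi_1,\dots,\xi_n]$ and $\mathfrak n=(\xi_1,\dots,\xi_n)$, so that $\mathfrak n/\mathfrak n^2=Q^*$. Consider the Tits form $q$ of $\Gamma$ and its perturbation $f$:
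$$q=\sum_x\xi_x^2-\sum_{x<y}m_{xy}\xi_x\xi_y,\qquad f=q+\xi_1\xi_2\cdots\xi_n.$$
The polynomial $f$ is monic and quadratic in each $\xi_x$. Hence it is fixed by the involution $\tilde\sigma_x$ of $P$ that fixes $\xi_y$ for $y\ne x$ and satisfies
$$\tilde\sigma_x(\xi_x)=-\xi_x+\sum_ym_{xy}\xi_y-\prod_{y\ne x}\xi_y.$$
This involution preserves $\mathfrak n$ and acts on $\mathfrak n/\mathfrak n^2$ by $\lambda\mapsto\lambda\circ\sigma_x$. We also have
\begin{equation}\label{vieta}
\xi_x\,\tilde\sigma_x(\xi_x)=q|_{\xi_x=0}-f.
\end{equation}

\begin{prop}\label{descent}
Let $\psi$ be a $k$-automorphism of $P$ with $\psi(f)=cf$ for a nonzero $c\in k$. Then $\psi(\mathfrak n)=\mathfrak n$, and $\psi$ acts on $\mathfrak n/\mathfrak n^2$ as a scalar multiple of $\lambda\mapsto\lambda\circ w$ for some $w\in\Wt$.
\end{prop}

\begin{proof}
Put $g_x=\psi(\xi_x)$ and $d_x=\deg g_x\ge1$. We use induction on $d=\sum d_x$, starting from the equation
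\begin{equation}\label{markoff}
q(g_1,\dots,g_n)+g_1\cdots g_n=cf.
\end{equation}

Let $d=n$. The terms of degree $n$ in \eqref{markoff} show that $g_x=a_x\xi_{\kappa x}+b_x$ for a permutation $\kappa$ and scalars $a_x\ne0$ and $b_x$. The terms of degree $n-1>2$ show that all $b_x$ vanish. The quadratic terms give $a_x^2=c$ and $a_xa_ym_{xy}=c\,m_{\kappa x,\kappa y}$. Since $a_xa_y=\pm c$ and the multiplicities are nonnegative integers, $\kappa\in\Aut\Gamma$ and $a_x=a_y$ for adjacent $x,y$. As $\Gamma$ is connected, all $a_x$ are equal.

Let $d>n$, and choose $x$ with $d_x$ maximal. The product in \eqref{markoff} has degree $d>\deg f$, so $d=\deg q(g_1,\dots,g_n)\le2d_x$. It follows that $2d_x>n$, and that $d_x>d_y$ for all $y\ne x$. Applying $\psi$ to \eqref{vieta}, we see that $g_x\cdot\psi\tilde\sigma_x(\xi_x)$ has degree less than $2d_x$. Hence $\deg\psi\tilde\sigma_x(\xi_x)<d_x$, and the induction hypothesis applies to $\psi\tilde\sigma_x$.
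\end{proof}

\begin{defn}
For a flag $\F=(F_1,\dots,F_s)$, define ideals of $P$ by
$$I_0=P,\qquad I_1=0,\qquad I_2=(f),\qquad I_{s+3-j}=F_j+\mathfrak n^2\quad(1\le j\le s),$$
and $I_i=P$ for $i\ge s+3$. Put $S(\F)=\bigoplus_{i\ge0}I_it^i\subseteq P[t]$.
\end{defn}

Since $I_1\subseteq I_2\subseteq\cdots$, the space $S(\F)$ is a subalgebra of $P[t]$. It is a finitely generated module over its subalgebra $P[t^{s+3}]$, and hence a finitely generated domain.

\begin{prop}\label{rings}
For flags $\F$ and $\F'$ of the same type, the $k$-algebras $S(\F)$ and $S(\F')$ are isomorphic if and only if $\F$ and $\F'$ are conjugate.
\end{prop}

\begin{proof}
Let $\F'=\F w$ with $w\in\Wt$. A suitable composition of the $\tilde\sigma_x$ and a permutation of the variables fixes $f$ and acts on $\mathfrak n/\mathfrak n^2$ by $\lambda\mapsto\lambda\circ w$. Extended by $t\mapsto t$, it maps $S(\F)$ onto $S(\F')$.

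Conversely, let $\Psi:S(\F)\to S(\F')$ be an isomorphism. Both algebras have normalization $P[t]$, so $\Psi$ extends to an automorphism of $P[t]$ that matches their conductors. Each conductor contains $t^{s+3}$, and it lies in $(t)$ because $I_1=0$. So both conductors have radical $(t)$, and $\Psi(t)=at$ for a nonzero $a\in k$.

Let $\psi$ be the induced automorphism of $P=P[t]/(t)$. For $g\in I_i$, the element $\Psi(gt^i)$ of $S(\F')$ is congruent to $a^i\psi(g)t^i$ modulo $t^{i+1}$. Hence $\psi(I_i)\subseteq I_i'$, and equality follows by considering $\Psi^{-1}$. The case $i=2$ shows that Proposition \ref{descent} applies to $\psi$. The cases $3\le i\le s+2$ then show that $\F'=\F w$ for some $w\in\Wt$.
\end{proof}

\begin{thm}\label{varieties}
Let $\mathcal N$ be the nonrecursive set of Theorem \ref{orbit}. There is a computable sequence of finite presentations of commutative domains $S_0,S_1,S_2,\dots$ over $\ZZ$ such that, for every field $k$ of characteristic zero and every $i>0$, the following are equivalent.
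\begin{itemize}
\item[(a)] $i\in\mathcal N$.
\item[(b)] The rings $S_i$ and $S_0$ are isomorphic.
\item[(c)] The irreducible affine $k$-varieties with coordinate rings $S_i\otimes k$ and $S_0\otimes k$ are isomorphic.
\end{itemize}
In particular, neither {\rm(b)} nor {\rm(c)} can be decided by an algorithm.
\end{thm}

\begin{proof}
Take the flags $\F_i$ of Theorem \ref{orbit}, form $S(\F_i)$ over $\QQ$, and let $S_i$ be its intersection with $\ZZ[\xi_1,\dots,\xi_n,t]$. The integral polynomials in $(f)$ are generated by $f$. Those in $F_j+\mathfrak n^2$ are generated by the quadratic monomials and a basis of the lattice of integral forms in $F_j$. Thus a finite set of generators of the ring $S_i$ can be computed from $\F_i$. Elimination by Gr\"obner bases over $\ZZ$ gives the relations among them. Moreover, $S_i\otimes k$ is the algebra $S(\F_i)$ formed over $k$.

The isomorphisms in the first part of the proof of Proposition \ref{rings} come from automorphisms of $\ZZ[\xi_1,\dots,\xi_n,t]$, so (a) implies (b). Clearly (b) implies (c), and (c) implies (a) by Proposition \ref{rings}.
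\end{proof}

\end{document}
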